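\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\eps{\varepsilon}
\def\Spin{\operatorname{Spin}}
\def\Hess{\operatorname{Hess}}
\def\tr{\operatorname{tr}}
\def\Int{\operatorname{Int}}
\def\supp{\operatorname{supp}}
\def\Id{\operatorname{Id}}

\begin{document}

\title[Convex $G_2$ and $\Spin(7)$ manifolds]{Topological characterization of Cayley convex and coassociative convex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harvey and Lawson proved that a manifold which is strictly convex for the Cayley or the coassociative calibration has the homotopy type of a $4$--dimensional complex. We prove the converse, in the form that Eliashberg's theorem takes for Stein manifolds. A compact domain in a $\Spin(7)$ or $G_2$ manifold is isotopic to a strictly convex one if and only if it is built from handles of index at most four, and there is a version for infinitely many handles. It follows that a connected manifold of dimension eight or seven carries a strictly convex metric with holonomy $\Spin(7)$ or $G_2$ if and only if it is spin and has an exhausting Morse function with indices at most four. As an application, every closed simply connected spin $6$--manifold is the strictly mean-convex boundary, in the sense of Donaldson, of a compact manifold with holonomy $G_2$.
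\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Convexity restricts topology through Morse theory, and it is natural to ask whether it imposes any further restriction. The model case is that of Stein manifolds. A.~Andreotti and T.~Frankel \cite{AF} observed that a Stein manifold of complex dimension $n$ is built from handles of index at most $n$. Thirty years later Y.~Eliashberg \cite{El} proved that, for $n>2$, this condition and the existence of an almost complex structure characterize the smooth manifolds that carry a Stein structure. His theorem also has an ambient form: such a handlebody inside a given complex manifold is isotopic to a Stein domain \cite{CE}. The theorem fails for $n=2$, where the attaching circle of a $2$--handle cannot always be made Legendrian with the required framing.

R.~Harvey and H.~B.~Lawson \cite{HL2} extended plurisubharmonicity to every manifold with a calibration $\phi$. The role of Stein manifolds is then played by the \emph{strictly $\phi$--convex} ones, which have an exhausting function whose Hessian has positive trace on all calibrated planes. They proved that the Andreotti--Frankel theorem survives, with $n$ replaced by the largest dimension of a \emph{free} subspace, that is, one containing no calibrated plane. For the Cayley form of a $\Spin(7)$ manifold and the coassociative form of a $G_2$ manifold this number is four.

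In the opposite direction, Harvey and Lawson showed that every free submanifold has strictly convex tubular neighbourhoods, with the aim of realizing the topological types allowed by Morse theory \cite[Theorem 6.6]{HL2}. \.I.~\"Unal developed this method by constructing free submanifolds, explicitly and through the $h$--principle \cite{U1,U2}. For the two calibrations above it yields homotopy types of manifolds of dimension at most four, so it does not reach $S^4\vee S^4$. In the coassociative case it does not reach $S^4$ either: the $G_2$ three--form has no zeros on a free $4$--manifold, so a closed one has Euler characteristic zero. What is missing is a theorem for attaching handles of the critical index.

In this article we prove that theorem for the Cayley and the coassociative calibrations. Every handlebody with handles of index at most four is isotopic to a strictly convex domain (Theorems \ref{thm:compact} and \ref{thm:open}), and this leads to a characterization of the smooth manifolds that carry a strictly convex metric of exceptional holonomy (Theorem \ref{thm:intrinsic}). In particular no framing obstruction appears, although a $4$--handle in a $\Spin(7)$ manifold has the middle dimension and the degree of the calibration, like a $2$--handle in a complex surface. A handle of index four is attached in the following steps:
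\begin{enumerate}
\item Modify the convex domain so that its boundary contains a piece of a standard attaching sphere.
\item Use convex integration to put the rest of the attaching sphere in a nondegenerate position.
\item Twist the sphere along calibrated planes, and solve a first order equation, so that a natural $3$--form vanishes on it. This replaces the Legendrian condition.
\item Check that the twisting creates no homotopical obstruction, and use convex integration again to make the core disc free.
\item Surround the core by a strictly convex hypersurface.
\end{enumerate}

The general plan and the induction over the handles are Eliashberg's \cite{El,CE}, and steps (2) and (4) use M.~Gromov's theorem on directed embeddings \cite{Gr}. Step (5) adapts the bending arguments of \cite{GL,LM,Sh}, which suffice by themselves for handles of index at most three. The twisting is a variant of J.~Nash's spirals \cite{Na}. The main observation is that convexity of the boundary is exactly the nonintegrability condition that makes it work. We do not treat the associative or the special Lagrangian calibrations.

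Section \ref{sec:prelim} contains the definitions and the linear algebra. The results are stated in Section \ref{sec:statements}. Section \ref{sec:surround} constructs convex neighbourhoods of attached discs, and Section \ref{sec:proofs} puts the discs in the required position and completes the proofs. Section \ref{sec:applications} gives applications to domains of Euclidean space and to convex boundaries.

\section{Convexity for the exceptional four--forms}\label{sec:prelim}

\subsection{Review of calibrated convexity}\hfill

Throughout the article $(X,\Phi)$ is a manifold of dimension $N$, without boundary, with a $G$--structure of one of the following kinds:
\begin{itemize}
\item $N=8$, $G=\Spin(7)$ and $\Phi$ is the Cayley form;
\item $N=7$, $G=G_2$ and $\Phi$ is the coassociative form, the Hodge dual of the $G_2$ three--form.
\end{itemize}
We always assume that $d\Phi=0$, as happens when the structure is torsion free. For the induced metric we have $|\Phi(e_1,\dots,e_4)|\le 1$ on orthonormal vectors, and the $4$--planes on which equality holds are called \emph{$\Phi$--planes}. Planes are unoriented, domains have smooth boundary, and diffeotopies are compactly supported and start at the identity. We refer to \cite{HL1} for the linear algebra of these forms.

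\begin{definition}[\cite{HL2}]
A smooth function $\rho$ is \emph{strictly $\Phi$--psh} if $\tr_\Pi\Hess\rho>0$ for every $\Phi$--plane $\Pi$.
\begin{itemize}
\item $X$ is \emph{strictly $\Phi$--convex} if it has a strictly $\Phi$--psh exhausting function.
\item A compact domain $W\subset X$ is \emph{strictly $\Phi$--convex} if $W=\{\rho\le c\}$, where $\rho$ is strictly $\Phi$--psh on a neighbourhood of $W$ and $c$ is a regular value.
\item The boundary of a compact domain is \emph{strictly $\Phi$--convex} if $\tr_\Pi\Hess\rho>0$ for every $\Phi$--plane $\Pi$ tangent to it. Here $\rho$ is any defining function that is negative inside.
\item A subspace of $T_xX$ is \emph{free} if it contains no $\Phi$--plane. A submanifold is \emph{free} if its tangent spaces are.
\end{itemize}
\end{definition}

If $\partial W$ is strictly $\Phi$--convex and $\rho$ is a defining function, then by compactness $\rho+A\rho^2$ is strictly $\Phi$--psh near $\partial W$ for large $A$. If $r$ is the distance to a submanifold, then along the submanifold $\frac12\Hess r^2$ is the squared length of the normal projection. So $r^2$ is strictly $\Phi$--psh near a free submanifold.

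\begin{lemma}[Harvey--Lawson]\label{lem:HL}\hfill
\begin{enumerate}
\item If $e_1,e_2,e_3,w$ is an orthonormal basis of a $\Phi$--plane, then $\Phi(e_1,e_2,e_3,\cdot)=\pm\langle w,\cdot\rangle$. Hence a $3$--plane lies in at most one $\Phi$--plane.
\item The critical points of a strictly $\Phi$--psh Morse function have index at most four.
\end{enumerate}
\end{lemma}

\begin{proof}
The functional in (1) has norm at most one and takes the value $\pm1$ at $w$. For (2) it is enough to see that no $5$--plane is free. If $N=8$, every $3$--plane lies in a Cayley plane, whose orthogonal complement is again Cayley. If $N=7$, every $2$--plane lies in an associative plane, whose orthogonal complement is coassociative. Apply this to the orthogonal complement of the $5$--plane.
\end{proof}

Being strictly $\Phi$--psh is an open condition in the fine $C^2$ topology, so the functions in the definition of convex manifolds and domains can be taken to be Morse.

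\subsection{Planes tangent to a hypersurface}\hfill

The group $G$ is transitive on unit vectors. Fix a unit vector $\nu$ and consider the $3$--form $\psi=\iota_\nu\Phi$ on $\nu^\perp$.

If $N=7$, the cross product with $\nu$ is a complex structure $J$ on $\nu^\perp\cong\CC^3$. The form $\psi$ is the imaginary part of a complex volume form, and the $\Phi$--planes in $\nu^\perp$ are the complex $2$--planes. If $N=8$, then $\psi$ is a $G_2$ three--form on $\nu^\perp$, and the restriction of $\Phi$ is its coassociative form. In both cases $\psi$ vanishes on the $\Phi$--planes contained in $\nu^\perp$, by Lemma \ref{lem:HL}.

For a $3$--plane $L\subset\nu^\perp$ let $\psi(L)\in[0,1]$ be the absolute value of $\psi$ on an orthonormal basis. Thus $L\oplus\RR\nu$ is free if and only if $\psi(L)<1$.

\begin{definition}
A $3$--plane $L\subset\nu^\perp$ is \emph{isotropic} if $\psi(L)=0$. For $N=7$ it is \emph{regular} if it is totally real. For $N=8$ it is \emph{regular} if $\psi(L)<1$.
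\end{definition}

In both dimensions there are planes that are both regular and isotropic.

\begin{lemma}\label{lem:regular}
Let $L\subset\nu^\perp$ be regular and let $P\subset L$ be a $2$--plane with orthonormal basis $e_1,e_2$.
\begin{enumerate}
\item The functional $\psi(e_1,e_2,\cdot)$ is not zero.
\item There is a $\Phi$--plane $\Pi(P,L)\subset\nu^\perp$, depending smoothly on $(\nu,P,L)$, such that $\Pi(P,L)\cap L=P$.
\item The vectors $v\in\nu^\perp$ for which $P+\RR v$ is not a regular $3$--plane form a linear subspace of codimension at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
If $N=7$, the vectors $e_1,e_2$ are independent over $\CC$, which gives (1). Take $\Pi(P,L)=P+JP$. This is also the subspace in (3).

If $N=8$, then $\psi(e_1,e_2,\cdot)=\langle n,\cdot\rangle$ for the unit vector $n=e_1\times e_2$, and the subspace in (3) is $P\oplus\RR n$. Apply the description of the case $N=7$ to $n\in\nu^\perp$. The complex $2$--planes of $\{\nu,n\}^\perp\cong\CC^3$ are $\Phi$--planes, and $P$ is a complex line. Write $L=P\oplus\RR v$ with $v\perp P$. The projection of $v$ to $\CC^3$ is not zero. Its Hermitian orthogonal complement contains $P$ and is orthogonal to $v$, and we take it as $\Pi(P,L)$.
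\end{proof}

On the boundary $\Sigma$ of a domain, $\nu$ will always be the outer unit normal, so that $\psi$ is a $3$--form on $\Sigma$. The next Lemma is the analogue of the fact that a strictly pseudoconvex hypersurface is a contact manifold (compare \cite[Section 2]{HL2}).

\begin{lemma}\label{lem:dpsi}
If $\Sigma$ is strictly $\Phi$--convex, then $d\psi$ is nonzero on every $\Phi$--plane tangent to $\Sigma$.
\end{lemma}

\begin{proof}
Extend $\nu$ as the gradient of the signed distance $\rho$ to $\Sigma$, and let $F_t$ be its flow. Let $\xi$ be the unit $4$--vector of a tangent $\Phi$--plane $\Pi$, with $\Phi(\xi)=1$. Then $\Phi(dF_t\xi)\le|dF_t\xi|$, with equality at $t=0$. The derivatives at $t=0$ therefore agree. As $d\Phi=0$, this gives $d\psi(\xi)=(\mathcal L_\nu\Phi)(\xi)=\tr_\Pi\Hess\rho>0$.
\end{proof}

\subsection{Directed embeddings}\hfill

Let $M$ be a manifold and let $\mathcal A$ be an open subset of the bundle of $k$--planes of $TM$. We say that $\mathcal A$ has \emph{thin complement} if, for every $L\in\mathcal A$ and every hyperplane $P\subset L$, the vectors $v$ with $P+\RR v\notin\mathcal A$ form a linear subspace of codimension at least two. By Lemmas \ref{lem:HL} and \ref{lem:regular}, this holds for the free $4$--planes of $X$ and for the regular $3$--planes of a hypersurface.

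A \emph{formal $\mathcal A$--directed submanifold} is a pair $(K,L_t)$. Here $K\subset M$ is a compact $k$--dimensional submanifold, possibly with boundary, and $L_t$, $t\in[0,1]$, is a homotopy of fields of $k$--planes along $K$ with $L_0=TK$ and $L_1\subset\mathcal A$. We use Gromov's $h$--principle for directed embeddings in the following form; see \cite[Section 2.4.5]{Gr}, \cite[Section 19.4]{EM} and \cite[Section 7.8]{CE}.

\begin{theorem}[Gromov]\label{thm:gromov}
Let $\mathcal A$ be open with thin complement. Let $(K,L_t)$ be a formal $\mathcal A$--directed submanifold such that $L_t$ is independent of $t$ near a closed set $C\subset K$. Then there is a path $(K_\lambda,L_{t,\lambda})$, $\lambda\in[0,1]$, of formal $\mathcal A$--directed submanifolds that starts at $(K,L_t)$, is constant near $C$, and satisfies $L_{t,1}=TK_1$ for all $t$. The isotopy $K_\lambda$ can be chosen arbitrarily $C^0$--small.
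\end{theorem}

\section{Statements of the Theorems}\label{sec:statements}

\subsection{Compact domains}\hfill

A \emph{$4$--handlebody} is a compact $N$--manifold that has a handle decomposition with all indices at most four. Our main result, proved in Section \ref{sec:proofs}, is the following.

\begin{theorem}\label{thm:compact}
A compact domain $V\subset X$ is carried onto a strictly $\Phi$--convex domain by some diffeotopy of $X$ if and only if it is a $4$--handlebody. The diffeotopy can be supported in any neighbourhood of $V$.
\end{theorem}

\subsection{Manifolds of arbitrary type}\hfill

With infinitely many handles, the diffeotopy is replaced by an isotopy of the manifold into itself.

\begin{theorem}\label{thm:open}
Assume that $X$ has an exhausting Morse function with all indices at most four. Then there is a smooth family of embeddings $h_t:X\to X$, $t\in[0,1]$, such that $h_0=\Id$ and $h_1(X)$ is strictly $\Phi$--convex.
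\end{theorem}

The Theorem applies in particular to open subsets of a given $\Spin(7)$ or $G_2$ manifold.

\subsection{The topological characterization}\hfill

\begin{theorem}\label{thm:intrinsic}
For a connected manifold $M$ of dimension $8$ (respectively $7$), without boundary, the following are equivalent:
\begin{enumerate}
\item $M$ has a metric with holonomy equal to $\Spin(7)$ (respectively $G_2$) that is strictly convex for the Cayley (respectively coassociative) form.
\item $M$ is spin and has an exhausting Morse function with all indices at most four.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof (of Theorem \ref{thm:intrinsic})]
Since $G$ is simply connected, (1) implies (2) by Lemma \ref{lem:HL}.

Assume (2). Then $M$ is open and has the homotopy type of a $4$--complex. Hence spin bundles of rank $N$ over $M$ are classified by the class $\frac{p_1}2\in H^4(M;\ZZ)$, and every element of this group is the pullback of a generator of $H^4(S^4;\ZZ)$.

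Let $Y$ be the total space of the negative spinor bundle of $S^4$ if $N=8$, and of $\Lambda^2_-T^*S^4$ if $N=7$. Bryant and Salamon \cite{BS} constructed a metric with holonomy $G$ on $Y$. These two bundles have $p_1=\pm2$ and $p_1=\pm4$, and $TS^4$ is stably trivial. So $\frac{p_1}2(Y)$ is a generator if $N=8$ and twice a generator if $N=7$.

When $N=7$ the class $\frac{p_1}2(M)$ is divisible by two. Indeed, it reduces modulo two to $w_4$. On a closed spin $7$--manifold $w_4$ is the fourth Wu class, which vanishes for dimensional reasons. Applying this to the doubles of compact domains of $M$, we see that $w_4(M)$ vanishes on $H_4(M;\ZZ/2)$, so it is zero.

In both cases we obtain a map $f:M\to Y$ with $TM\cong f^*TY$. By the immersion theorem for open manifolds \cite{Ph}, $f$ is homotopic to a local diffeomorphism. Pull back the torsion free $G$--structure by it, and then by the embedding $h_1$ of Theorem \ref{thm:open}. The result is strictly convex and has holonomy contained in $G$. The metric of $Y$ is Ricci flat, hence real analytic \cite{DK}, so its local holonomy groups are all equal to $G$ \cite[Section II.10]{KN}. The holonomy of $M$ is therefore $G$.
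\end{proof}

\begin{remark}
The metrics are not asserted to be complete, and in general they cannot be. A finitely generated fundamental group of a complete Ricci flat manifold has polynomial growth, while (2) allows any finitely presented group.
\end{remark}

\section{Convex surroundings}\label{sec:surround}

\subsection{Well attached discs}\hfill

Let $W$ be a compact domain with boundary $\Sigma$. An embedded closed disc $D$ is \emph{attached} to $W$ if $D\cap W=\partial D\subset\Sigma$ and $D$ is transverse to $\Sigma$. We write $\Lambda=\partial D$.

\begin{definition}
An attached disc of dimension at most four is \emph{well attached} if it is free and
\begin{equation}\label{eq:well}\tag{W}
\text{every $\Phi$--plane $\Pi$ with $\dim(\Pi\cap T\Lambda)=3$ is tangent to $\Sigma$.}
\end{equation}
\end{definition}

Attached discs of dimension at most three are always well attached. For a $4$--disc, Lemma \ref{lem:HL}(1) shows that \eqref{eq:well} holds wherever $T\Lambda$ is isotropic.

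\begin{lemma}\label{lem:surround}
Let $\Sigma$ be strictly $\Phi$--convex, let $D$ be well attached and let $U$ be a neighbourhood of $D$. Then a diffeotopy supported in $U$ takes the union of $W$ and a thin handle with core $D$, with its corners rounded, to a domain $W'$ with strictly $\Phi$--convex boundary.
\end{lemma}

\begin{proof}
If $D$ is a point, add a small ball. Otherwise let $\rho$ be a defining function of $W$ that is strictly $\Phi$--psh near $\Sigma$. Prolong $D$ slightly into $W$ and let $r$ be the distance to the prolonged disc. Take $r_0>0$ so small that $r^2$ is smooth on $T=\{r\le r_0,\ \rho\ge-r_0\}\subset U$. We also require that, on the part of $T$ where $|\rho|\le r_0$ and $r>0$, the function $\rho$ is strictly $\Phi$--psh and $d\rho,dr$ are independent.

Let $S(v)$ be the squared length of the projection of $v$ to the subspace that is tangent to the fibres of the tubular neighbourhood and orthogonal to $\nabla r$. Since $dr^2+r\Hess r=\frac12\Hess r^2=dr^2+S+O(r)$, we have
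\begin{equation}\label{eq:hessr}
\Hess r=\frac1rS+O(1).
\end{equation}
Inside $T$, the boundary of $W'$ will be $\{(r,\rho)\in\gamma\}$ for a plane curve $\gamma$. It starts along the axis $\rho=0$ at $r=r_0$, moves to the left, and ends with a vertical ray on which $r$ is a small positive constant. Such a hypersurface bounds a domain of the required isotopy type.

\emph{The first part of the curve.} Let $\beta(r)$ be a cutoff function equal to $1$ for $r\le r_0/2$ and to $0$ near $r_0$. By \eqref{eq:hessr}, the Hessian of $r\beta(r)$ is bounded from below. So we can fix a small $\theta_0>0$ such that $\rho+r\beta(r)\tan\theta_0$ is strictly $\Phi$--psh where $|\rho|\le r_0$ and $0<r\le r_0$. We let $\gamma$ follow the zero set of this function, which approaches the origin along the ray $\rho=-r\tan\theta_0$.

\emph{An estimate.} We claim that there are $\mu,\delta>0$ with the following property. Consider a point of $T$ with $0<r\le\delta$, and an angle $\theta$ such that either $\theta\in[\theta_0,\pi/2]$ and $|\rho|\le\delta$, or $\theta=\pi/2$ and $\rho\ge-\delta$. Then
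\[
\tr_\Pi S\ge\mu\quad\text{for every $\Phi$--plane }\Pi\subset\ker(\cos\theta\,d\rho+\sin\theta\,dr).
\]
Otherwise we pass to a limit. We obtain a point $x\in D$, a unit normal vector $e$, an angle $\theta\in[\theta_0,\pi/2]$, and a $\Phi$--plane $\Pi\subset T_xD\oplus\RR e$ on which $\cos\theta\,d\rho+\sin\theta\langle e,\cdot\rangle$ vanishes. If $\theta<\pi/2$, then $x\in\Lambda$. The kernel of this functional in $T_xD\oplus\RR e$ then contains $T_x\Lambda$ as a hyperplane, so $\dim(\Pi\cap T_x\Lambda)=3$, and \eqref{eq:well} gives $d\rho|_\Pi=0$. For every value of $\theta$ we conclude that $\Pi\perp e$. Then $\Pi\subset T_xD$, which contradicts that $D$ is free.

\emph{The second part of the curve.} Let $(\sin\theta,\cos\theta)$ be the outer normal of $\gamma$ and let $\kappa\ge0$ be the derivative of $\theta$ with respect to arc length. Let $\sigma$ be the signed distance to $\gamma$, composed with $(r,\rho)$. Along $\{\sigma=0\}$,
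\[
\Hess\sigma=\cos\theta\Hess\rho+\sin\theta\Hess r-\kappa\,(\sin\theta\,d\rho-\cos\theta\,dr)^2.
\]
Wherever the claim applies, the tangent $\Phi$--planes therefore satisfy
\[
\tr_\Pi\Hess\sigma\ge\frac{\mu\sin\theta_0}{r}-C-C\kappa,
\]
with $C$ independent of $\gamma$. Put $c=\mu\sin\theta_0/(4C)$. The trace is positive if $r\kappa\le2c$ and $r<2c$.

The equation $r\kappa=c$ has the solutions $r=r_1\exp(-\sin\theta/c)$. They turn from the angle $\theta_0$ to the angle $\pi/2$ along a compact arc of the half plane $r>0$. Join such an arc to the ray above and to a vertical ray, and smooth the two junctions keeping $0\le r\kappa\le2c$. This inequality is invariant under homotheties centred at the origin. After a sufficiently small homothety, the claim applies and $r<2c$ from the point where the curve leaves the first ray. This completes $\gamma$.
\end{proof}

\subsection{Enlargements}\hfill

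The following notion keeps track of the functions during the induction.

\begin{definition}
Let $W_0=\{\rho_0\le c_0\}$ be a strictly $\Phi$--convex domain, possibly empty. An \emph{enlargement} of $W_0$ is a compact domain $W$ with $W_0\subset\Int W$ such that
\begin{itemize}
\item $\partial W$ is strictly $\Phi$--convex;
\item $\rho_0|_{W_0}$ extends to a strictly $\Phi$--psh function $\eta$ on a neighbourhood of $W$, with $\eta>c_0$ outside $W_0$.
\end{itemize}
\end{definition}

A $C^2$--small perturbation of an enlargement is again an enlargement.

\begin{lemma}\label{lem:enlarge}
Let $W$ be an enlargement of $W_0$.
\begin{enumerate}
\item If $D$ is well attached to $W$ and $U$ is small enough, the domain $W'$ of Lemma \ref{lem:surround} is an enlargement of $W_0$.
\item The function $\eta$ can be chosen so that $W=\{\eta\le c\}$ for a regular value $c\ge c_0+1$.
\end{enumerate}
\end{lemma}

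\begin{proof}
(1) Extend $\eta$ smoothly to a neighbourhood of $W\cup D$, keeping $\eta>c_0$ outside $W_0$. Let $\chi\ge0$ vanish near $W$ and be positive at the points of $D$ where $\eta$ is not strictly $\Phi$--psh. Along $D$ we have $\Hess(\chi r^2)=\chi\Hess r^2$. Since $D$ is free, for large $A$ the function $\eta+A\chi r^2$ is strictly $\Phi$--psh at all points of $W\cup D$, and hence on a neighbourhood.

(2) Let $\rho$ be a defining function of $W$ that is strictly $\Phi$--psh near a collar $\{-\delta\le\rho\le0\}$ disjoint from $W_0$. Take $c>\max(c_0,\max_W\eta)+2$, and then $A$ with $c-A\delta<\min_W\eta-2$. On the collar replace $\eta$ by a regularized maximum of $\eta$ and $c+A\rho$, which is strictly $\Phi$--psh \cite[Remark 1.6]{HL2}.
\end{proof}

\section{Proofs of the Theorems}\label{sec:proofs}

By Section \ref{sec:surround}, the problem is to deform an attached $4$--disc into a well attached one. We first solve it formally, by a rotation of tangent planes. The attaching sphere of a formal solution cannot be expected to be regular everywhere when $N=7$. We confine its nonregular points to a disc where the problem is already solved, and then twist the rest of the sphere.

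In the first three subsections $W$ is an enlargement of $W_0$, with boundary $\Sigma$. All diffeotopies are the identity near $W_0$.

\subsection{Model discs and formal solutions}\hfill

\begin{definition}
A closed $3$--disc $H\subset\Sigma$ is a \emph{model disc} if there is a $4$--disc $D'\subset X$, with boundary $\Lambda'\supset H$ and inward unit conormal $\nu'$, such that
\begin{enumerate}
\item $\Phi$ vanishes on $TD'$;
\item a neighbourhood of $H$ in $\Lambda'$ lies in $\Sigma$, and $\nu'=\nu$ on it;
\item $T\Lambda'$ is regular with respect to $\nu'$ on $\Lambda'\setminus\Int H$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:model}
A diffeotopy takes $W$ to an enlargement of $W_0$ that contains a model disc in any prescribed component of its boundary.
\end{lemma}

\begin{proof}
Take a point $x\notin W$ close to that component, a unit vector $\nu'$ at $x$, and a $3$--plane $L\perp\nu'$ that is regular and isotropic with respect to $\nu'$. By Lemma \ref{lem:regular}(1), there is a small $5$--dimensional submanifold through $x$ on which $\Phi$ has no zeros and whose tangent space contains $L\oplus\RR\nu'$. On it the kernel of $\Phi$ is a line field, and $\Phi$ vanishes on a tangent hyperplane exactly when the hyperplane contains the line. In particular the line at $x$ lies in $L\oplus\RR\nu'$. Flow out along the line field a $3$--disc tangent to a complement of this line in $L\oplus\RR\nu'$. We obtain a $4$--dimensional submanifold $Y$ with $\Phi|_{TY}=0$ and $T_xY=L\oplus\RR\nu'$.

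Choose a $4$--disc $D'\subset Y$ whose boundary $\Lambda'$ is tangent to $L$ at $x$. Let $H\subset\Lambda'$ be the complement of an open disc around $x$, small enough for (3) to hold. Thicken a slightly larger disc of $\Lambda'$ towards the exterior of $D'$ and round the corners. This gives a closed $4$--ball in $Y$ whose boundary contains a neighbourhood of $H$, with outer normal $\nu'$ there. Write this ball as $\{g\le0\}$, where $g=|\cdot|^2-1$ in suitable coordinates.

Let $\pi$ be the normal projection to $Y$ and $r$ the distance to $Y$. As $Y$ is free, for large $A$ the function $g\circ\pi+Ar^2$ is strictly $\Phi$--psh on a fixed neighbourhood of $\{g\le 0\}$. So $B=\{g\circ\pi+Ar^2\le0\}$ is a strictly $\Phi$--convex $N$--ball disjoint from $W$, and $H$ is a model disc in $\partial B$. The union $W\cup B$ is an enlargement. Join $B$ to the prescribed component by an arc that misses $H$, and apply Lemmas \ref{lem:surround} and \ref{lem:enlarge} to the arc. The resulting boundary connected sum of $W$ and a ball is isotopic to $W$.
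\end{proof}

From now on, attached $4$--discs are taken orthogonal to $\Sigma$, so that $TD=T\Lambda\oplus\RR\nu$ along $\Lambda$. Any isotopy of the pair $(\Sigma,\Lambda)$ extends to a diffeotopy that carries $D$ through such discs, and we always move $D$ in this way.

\begin{definition}
An \emph{attaching datum} $(W,D,L_t)$ consists of a $4$--disc $D$ attached to $W$ and a homotopy $L_t\subset T\Sigma$ of fields of $3$--planes along $\Lambda$, with $L_0=T\Lambda$ and $\psi(L_1)<1$. It is \emph{fillable} if $L_t\oplus\RR\nu$ extends to a homotopy $E_t$ of fields of $4$--planes along $D$, with $E_0=TD$ and $E_1$ free.
\end{definition}

\begin{remark}\label{rem:invariance}
Fillability is preserved in continuous families of attaching data. Indeed, the free $4$--planes form a fibre bundle over $X$. Apply the homotopy extension property first to $E_1$, as a section of this bundle, and then to the whole homotopy $E_t$.
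\end{remark}

\begin{lemma}\label{lem:formal}
Let $D$ be a $4$--disc attached to a component of $\Sigma$ that contains a model disc. After an isotopy of $\Lambda$ in $\Sigma$, there are a fillable datum $(W,D,L_t)$ and an embedded closed cube $Q\subset\Lambda$ such that
\begin{enumerate}
\item $L_1$ is isotropic;
\item $L_t$ is independent of $t$ outside a compact set $K_0\subset\Int Q$;
\item $L_t$ is regular on $Q$ for every $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any two embedded $3$--discs in a component of $\Sigma$ are ambient isotopic. So we may assume that $\Lambda\cap\Lambda'$ contains a closed disc $H^+$, with $H$ in its interior, on which $\nu=\nu'$. By the disc theorem there is a diffeomorphism $j:D\to D'$ that is the identity on $H^+$, and we may arrange that $dj(\nu)=\nu'$ along $\Lambda$.

The disc $D$ deformation retracts to $H^+$, so the identity over $H^+$ extends to an isometry of the normal bundles of $D'$ and $D$. Adding the orthogonal part of $dj^{-1}$ we get a bundle isometry $A_0:j^*TX\to TX|_D$. It is the identity over $H^+$ and takes $TD'$, $T\Lambda'$, $\nu'$ to $TD$, $T\Lambda$, $\nu$. The same retraction gives a homotopy of isometries $A_t$, fixed over $H^+$, such that $A_1$ preserves the $G$--structures.

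Since $G$ is transitive on unit vectors, the homotopy lifting property gives $G$--automorphisms $R_t$ of $TX|_\Lambda$ with $R_tA_t\nu'=\nu$, equal to the identity for $t=0$ and over $H^+$. Extend the homotopy $R_t$ over $D$, starting at the identity, and set
\[
E_t=R_tA_t(TD'),\qquad L_t=R_tA_t(T\Lambda').
\]
As $R_1A_1$ preserves the $G$--structures, this datum is fillable, and $L_1$ is isotropic everywhere and regular on $\Lambda\setminus\Int H$. Moreover $L_t$ is constant on $H^+$.

Apply Theorem \ref{thm:gromov} to $\Lambda\setminus\Int H\subset\Sigma$ and to the regular planes, relative to a collar of the boundary. The isotopy is $C^0$--small, so it extends by the identity on $H$ to an isotopy of spheres. We get a family $(\Lambda_\lambda,L_{t,\lambda})$. Identify the bundles $TX|_{\Lambda_\lambda}$ by isomorphisms that are continuous in $\lambda$, preserve $\nu$ and the $G$--structure, and are the identity near $H$.

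Along $\Lambda_\lambda$ consider the homotopy that first follows $t\mapsto L_{t,\lambda}$ and then follows $L_{1,\lambda'}$ as $\lambda'$ decreases from $\lambda$ to $0$. These homotopies end at isotropic planes and form a continuous family of attaching data. All of them are fillable by Remark \ref{rem:invariance}. For $\lambda=1$ the homotopy is constant near $H$ and regular outside $H$. Take as $Q$ a large cube in $\Lambda_1\setminus H\cong\RR^3$.
\end{proof}

\subsection{Twisting the attaching sphere}\hfill

The next Lemma is the central step of the proof.

\begin{lemma}\label{lem:twist}
Let $(W,D,L_t)$ and $Q$ be as in Lemma \ref{lem:formal}. There is a compact set $K_1\subset\Int Q\setminus K_0$ and, for small $\eps>0$, an isotopy from the inclusion to an embedding $f_\eps:\Lambda\to\Sigma$ such that
\begin{enumerate}
\item $f_\eps^*\psi=0$ outside $K_1$;
\item as $\eps\to0$, $f_\eps$ tends to the inclusion uniformly on $\Lambda$, and in the $C^\infty$ topology near $K_1$;
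\item the sphere $f_\eps(\Lambda)$, with the constant homotopy of its tangent planes, defines a fillable datum.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=(x_1,x_2,s)\in[0,1]^3$ be the coordinates of $Q$, with coordinate fields $\partial_1,\partial_2,\partial_s$. The function $h=\psi(\partial_1,\partial_2,\partial_s)$ is supported in $K_0$, because $T\Lambda=L_1$ elsewhere.

\emph{Step 1: a normal form.} By Lemma \ref{lem:regular}(1) there is a vector field $Z$ on $\Sigma$ with $\psi(\partial_1,\partial_2,Z)=1$ on $Q$. Let $F_z$ be its flow. For small $|z|$ the cube $F_z(Q)$ is still regular. Its tangent planes $L$ contain the planes $P=dF_z\langle\partial_1,\partial_2\rangle$, and the $2$--form $\iota_Z\psi$ is nondegenerate on $P$. Choose a smooth frame $n_1(p,z),n_2(p,z)$ of the $\iota_Z\psi$--orthogonal complement of $P$ in $\Pi(P,L)$. Using the exponential map of $\Sigma$, define
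\[
\Theta(p,z,y)=\exp_{F_z(p)}(y_1n_1+y_2n_2),\qquad\Psi=\Theta^*\psi,
\]
for $|z|$ and $|y|$ small. We do not need $\Theta$ to be an immersion. By the choice of the $n_j$, and since $\psi$ vanishes on $\Pi(P,L)$, along $\{y=0\}$ we have
\begin{equation}\label{eq:vanish}
\Psi(\partial_1,\partial_2,\partial_{y_j})=\Psi(\partial_i,\partial_z,\partial_{y_j})=\Psi(\partial_i,\partial_{y_1},\partial_{y_2})=0,\quad i,j=1,2.
\end{equation}
Along $\{z=0\}$ write
\[
\Psi(\partial_1,\partial_2,\partial_{y_j})=\sum_im_{ij}(p)y_i+O(|y|^2).
\]
Replace $z$ by $z-\frac12\sum m_{ij}y_iy_j$ in the definition of $\Theta$. This does not alter $d\Theta$ along $\{y=0\}$, so \eqref{eq:vanish} persists. As $\Psi(\partial_1,\partial_2,\partial_z)=1$ on $Q$, it removes the symmetric part of $(m_{ij})$. We may thus assume that this matrix is skew, and we put $k=m_{12}$. The last equality of \eqref{eq:vanish} and Lemma \ref{lem:dpsi} give
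\[
2k=m_{12}-m_{21}=d\psi(\partial_1,\partial_2,n_1,n_2)\ne0\quad\text{on }Q.
\]

\emph{Step 2: an approximate solution.} Let $a=-h/k$. Choose cutoff functions $b$ and $\chi$ with compact support in $\Int Q$, such that $b=1$ near $K_0$ and $\chi=1$ near $\supp b$. Define
\[
y^\eps(p)=\eps\,\big(a(p)\cos\tau,\ b(p)\sin\tau\big),\qquad\tau=s/\eps^2.
\]
Let $\psi_\eps$ be the pullback of $\Psi$ by $(p,z)\mapsto(p,z,y^\eps(p))$. It is a $3$--form on the $4$--manifold $Q\times(-\delta,\delta)$, for a small fixed $\delta$.

In its coefficients the only unbounded factor is $\partial_sy^\eps$, of order $\eps^{-1}$. This factor is always multiplied either by some $\partial_iy^\eps$, of order $\eps$, or by one of the first two expressions in \eqref{eq:vanish}, which vanish for $y=0$. Hence the coefficients of $\psi_\eps$ are functions of $(p,z,\tau,\eps)$ that are periodic in $\tau$ and smooth up to $\eps=0$. In particular all their derivatives in $(x_1,x_2,z)$ are bounded independently of $\eps$.

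Along $\{z=0\}$, the last equality of \eqref{eq:vanish} shows that the terms containing both $\partial_iy^\eps$ and $\partial_sy^\eps$ are $O(\eps)$. Therefore
\begin{align}
\psi_\eps(\partial_1,\partial_2,\partial_s)&=h+k\,(y_1^\eps\partial_sy_2^\eps-y_2^\eps\partial_sy_1^\eps)+O(\eps)\notag\\
&=h+kab+O(\eps)=O(\eps),\label{eq:approx}
\end{align}
and the same estimate holds for all derivatives in $x=(x_1,x_2)$.

\emph{Step 3: an exact solution.} For $\delta$ and $\eps$ small, $\psi_\eps(\partial_1,\partial_2,\partial_z)$ is close to $1$. So the kernel of $\psi_\eps$ is spanned by a vector field $\partial_s+V_1\partial_1+V_2\partial_2+V_3\partial_z$. The $V_i$ and their derivatives in $(x,z)$ are uniformly bounded. By \eqref{eq:approx}, $V_3|_{z=0}$ is $O(\eps)$ with all its derivatives in $x$. The form $\psi_\eps$ vanishes on the graph $z=u(x,s)$ if and only if the graph is tangent to the kernel, that is,
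\begin{equation}\label{eq:pde}
\partial_su+V_1\partial_1u+V_2\partial_2u=V_3.
\end{equation}

Multiply the $V_i$ by a fixed cutoff function that has compact support in $\Int Q\times(-\delta,\delta)$ and equals $1$ near $\supp\chi\times\{0\}$. We solve the resulting equation by characteristics, with $s$ as time and $u=0$ for $s=0$. If $V_3$ is replaced by $V_3-V_3|_{z=0}$, the set $\{z=0\}$ is invariant. By Gronwall's inequality, applied to the equations and to their variational equations, the flow on this set and its inverse are bounded in every $C^l$ norm independently of $\eps$. For the same reason, the true flow of $\{z=0\}$ differs from it by $O(\eps)$ in every $C^l$ norm. Hence the characteristics sweep out the graph of a smooth function $u^\eps$ on $Q$, which is $O(\eps)$ with all its derivatives in $x$. Equation \eqref{eq:pde} then gives $\partial_su^\eps=O(\eps)$.

Outside $\supp b$ the $V_i$ do not depend on $\eps$, and $V_3|_{z=0}=0$. Differentiating \eqref{eq:pde}, we see that all the derivatives of $u^\eps$ are $O(\eps)$ there.

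For $\lambda\in[0,1]$ define
\[
f_\eps^\lambda(p)=\Theta\big(p,\ \lambda\chi(p)u^\eps(p),\ \lambda y^\eps(p)\big)
\]
on $Q$, and extend it as the inclusion on the rest of $\Lambda$. By Lemma \ref{lem:regular}(2) the vectors $\partial_1,\partial_2,\partial_s,n_1,n_2$ are independent. So $(p,y)\mapsto\Theta(p,0,y)$ embeds the product of $Q$ and a fixed small disc, and so does the $C^1$--close map $(p,y)\mapsto\Theta(p,\lambda\chi u^\eps,y)$. Restricting to the graph of $\lambda y^\eps$, we find that $f^\lambda_\eps$ is an embedding on $Q$. It is $C^0$--close to the inclusion and equal to it outside $\supp\chi\subset\Int Q$, so it is an embedding of $\Lambda$.

Properties (1) and (2) now hold for $f_\eps=f^1_\eps$ and $K_1=\supp\chi\setminus\Int\{\chi=1\}$.

\emph{Step 4: fillability.} Over $Q$, continue the coordinate frame to a frame $e_{1,t},e_{2,t},v_t$ of $L_t$, and put $P_t=\langle e_{1,t},e_{2,t}\rangle$. All the $L_t$ are regular. So we can continue $n_j(\cdot,0)$ to vector fields $n_{j,t}$ that span a complement of $P_t$ in $\Pi(P_t,L_t)$. For $w:Q\to\RR^2$ with compact support in $\Int Q$, define
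\[
L_t[w]=P_t\oplus\RR\,(v_t+w_1n_{1,t}+w_2n_{2,t})
\]
on $Q$, and $L_t[w]=T\Lambda$ elsewhere. The five vectors involved are independent and $\psi(e_{1,t},e_{2,t},n_{j,t})=0$. By compactness there is a constant $C$ such that, pointwise,
\begin{equation}\label{eq:decay}
\psi(L_t[w])\le C\,\frac{\psi(L_t)}{1+|w|}.
\end{equation}

For $\mu\in[0,1]$ let $w^\mu=\eps^{-1}(-a\sin\mu\tau,\ b\cos\mu\tau)$. Consider the path of pairs $(t,w)$ made of three segments:
\begin{itemize}
\item $(0,w^\mu)$, with $\mu$ going from $1$ to $0$;
\item $(t,w^0)$, with $t$ going from $0$ to $1$;
\item $(1,\mu w^0)$, with $\mu$ going from $1$ to $0$.
\end{itemize}
Along the whole path, \eqref{eq:decay} gives $\psi(L_t[w])=O(\eps)$. On the first segment, $\psi(L_0)$ is bounded by a multiple of $|a|$, and $|w^\mu|\ge\eps^{-1}\min(|a|,1)$. On the second, $\psi(L_t)$ vanishes outside $K_0$, and $|w^0|=\eps^{-1}$ on $K_0$. On the third, $\psi(L_1)=0$.

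To each pair $(t,w)$ of the path associate the homotopy $\lambda\mapsto L_{\lambda t}[\lambda w]$. For small $\eps$ this is a continuous family of attaching data, and it ends with the given one. By Remark \ref{rem:invariance}, the homotopy $\lambda\mapsto L_0[\lambda w^1]$ is fillable.

On the other hand, identifying nearby tangent spaces of $\Sigma$ by parallel transport along short geodesics, we have
\begin{align*}
\partial_if^\lambda_\eps&=\partial_i+O(\eps),\qquad i=1,2,\\
\partial_sf^\lambda_\eps&=\partial_s+\lambda(w^1_1n_1+w^1_2n_2)+O(\eps)(1+\lambda|w^1|).
\end{align*}
So the tangent planes of $f^\lambda_\eps$ are $O(\eps)$--close to $L_0[\lambda w^1]$, uniformly in $p$ and $\lambda$. Joining the two by short geodesics in the Grassmannian, we see that these tangent planes, transported to $\Lambda$, also form a fillable homotopy.

Finally, for each $\lambda_0$ transport the tangent planes of $f_\eps^\lambda$, $\lambda\in[\lambda_0,1]$, to the sphere $f_\eps^{\lambda_0}(\Lambda)$. The last planes always satisfy $\psi=O(\eps)$, so this is a continuous family of attaching data. For $\lambda_0=1$ it is the constant homotopy on $f_\eps(\Lambda)$, which proves (3).
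\end{proof}

\subsection{Attaching one handle}\hfill

\begin{proposition}\label{prop:handle}
Let $W$ be an enlargement of $W_0$, and let $W^+\subset X$ be obtained from $W$ by attaching a handle of index at most four. Then a diffeotopy that is the identity near $W_0$ takes $W^+$ to an enlargement of $W_0$.
\end{proposition}

\begin{proof}
Let $D$ be the core of the handle. By Lemmas \ref{lem:surround} and \ref{lem:enlarge}, and the uniqueness of tubular neighbourhoods, it suffices to move $(W,D)$ by a diffeotopy to an enlargement with a well attached disc. There is nothing to do if $\dim D\le3$.

If $\dim D=4$, apply Lemmas \ref{lem:model}, \ref{lem:formal} and \ref{lem:twist}, and put $\Lambda_\eps=f_\eps(\Lambda)$. Condition \eqref{eq:well} holds on $\Lambda_\eps$ outside $f_\eps(K_1)$. Near this set $\Lambda_\eps$ converges smoothly to $\Lambda$, which is regular and isotropic near $K_1$.

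Suppose that $N=7$. A regular isotropic plane lies in no $\Phi$--plane. Indeed, such a $\Phi$--plane would be tangent to $\Sigma$ by Lemma \ref{lem:HL}(1), and a complex $2$--plane contains no totally real $3$--plane. Lying in no $\Phi$--plane is an open condition, so \eqref{eq:well} holds on all of $\Lambda_\eps$ for small $\eps$.

Suppose that $N=8$. We tilt $\Sigma$ slightly along $\Lambda_\eps$. Let $w_\eps$ be a unit normal field of $\Lambda_\eps$ in $X$ such that $T\Lambda_\eps\oplus\RR w_\eps$ is a $\Phi$--plane, and let $\rho$ be a defining function of $W$. By Lemma \ref{lem:HL}(1), the function $g_\eps=d\rho(w_\eps)$ is supported in $f_\eps(K_1)$ and tends to zero in $C^\infty$. By Lemma \ref{lem:twist}(2), near $f_\eps(K_1)$ the sphere has a tubular neighbourhood of radius independent of $\eps$ that meets $\Lambda_\eps$ only in the zero section. In its normal coordinates $(p,v)$ put
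\[
\rho_\eps=\rho-\beta(|v|)\,g_\eps(p)\,\langle v,w_\eps(p)\rangle,
\]
where $\beta$ is a fixed cutoff function equal to $1$ near $0$, and put $\rho_\eps=\rho$ elsewhere. Then $\rho_\eps$ vanishes on $\Lambda_\eps$, $d\rho_\eps(w_\eps)=0$, and $\rho_\eps\to\rho$ in $C^\infty$. For small $\eps$ the domain $\{\rho_\eps\le0\}$ is an enlargement in whose boundary $\Lambda_\eps$ satisfies \eqref{eq:well}. Along the linear interpolation from $\rho$ to $\rho_\eps$ the quantity $\psi(T\Lambda_\eps)$ remains small, so fillability is preserved.

In both cases \eqref{eq:well} now holds and the constant homotopy is fillable. Thus there is a homotopy $E_t$ from $TD$ to a field of free planes that is constant along $\partial D$. Since freeness is open, we can make it constant near a collar of $\partial D$. Theorem \ref{thm:gromov}, applied to the free $4$--planes, gives a $C^0$--small isotopy from $D$ to a free disc, fixed on this collar. The discs stay attached during the isotopy, and the last one is well attached.
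\end{proof}

\subsection{Proofs of the Theorems for compact domains and for manifolds of arbitrary type}\hfill

\begin{proof}[Proof (of Theorem \ref{thm:compact})]
The condition is necessary by Lemma \ref{lem:HL}. For the converse, replace $X$ by the given neighbourhood of $V$. Choose compact domains $\emptyset=V_0\subset V_1\subset\dots\subset V_m=V$, where $V_{j+1}$ is obtained from $V_j$ by adding a collar and at most one handle, of index at most four.

We construct diffeomorphisms $\Gamma_j$ of $X$, with $\Gamma_0=\Id$, and strictly $\Phi$--convex domains $W_j=\Gamma_j(V_j)=\{\rho_j\le c_j\}$ such that
\begin{enumerate}
\item $\Gamma_{j+1}\circ\Gamma_j^{-1}$ is the end of a diffeotopy that is the identity near $W_j$;
\item $W_j\subset\Int W_{j+1}$ and $c_{j+1}\ge c_j+1$;
\item $\rho_{j+1}=\rho_j$ on $W_j$, and $\rho_{j+1}>c_j$ on $W_{j+1}\setminus W_j$.
\end{enumerate}
Suppose that $\Gamma_j$ and $\rho_j$ are given. For small $\delta>0$ the domain $W=\{\rho_j\le c_j+\delta\}$ is an enlargement of $W_j$. By uniqueness of collars, a diffeotopy that is the identity near $W_j$ takes $\Gamma_j(V_{j+1})$ to $W$ with at most one handle attached. Proposition \ref{prop:handle} moves this domain to an enlargement $W_{j+1}$ of $W_j$, and Lemma \ref{lem:enlarge}(2) provides $\rho_{j+1}$ and $c_{j+1}$. The domain $\Gamma_m(V)$ is the required one.
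\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:open})]
Perturb the Morse function so that its critical values are distinct. Its sublevel sets give an infinite sequence of domains $V_j$ as in the previous proof, whose union is $X$. Construct $\Gamma_j$, $W_j$ and $\rho_j$ for all $j$.

Run the diffeotopy from $\Gamma_j$ to $\Gamma_{j+1}$ during the interval $[1-2^{-j},1-2^{-j-1}]$, keeping it stationary near the endpoints. This defines $h_t$ for $t<1$. On $V_j$ the map $h_t$ is independent of $t$ for $t\ge1-2^{-j}$. So the family extends smoothly to $t=1$, and $h_1$ is an embedding with image $\bigcup_jW_j$.

By (2) and (3), the functions $\rho_j$ define a strictly $\Phi$--psh function $\rho$ on $h_1(X)$ with $\{\rho\le c_j\}=W_j$. These sets are compact and $c_j\to\infty$, so $\rho$ is exhausting.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Homotopy types of convex domains}\hfill

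A smooth regular neighbourhood of a polyhedron of dimension at most four is a $4$--handlebody. Theorem \ref{thm:compact} thus gives the following converse of \cite[Theorem 6.2]{HL2} in flat space.

\begin{corollary}
Every compact polyhedron of dimension at most four in $\RR^7$ or $\RR^8$ has a regular neighbourhood that is isotopic to a strictly $\Phi$--convex domain. The homotopy types of the compact strictly Cayley convex domains of $\RR^8$ are exactly those of the finite complexes of dimension at most four.
\end{corollary}

\begin{proof}
For the second statement, recall Stallings' theorem that every finite $n$--complex is homotopy equivalent to a compact $n$--dimensional polyhedron in $\RR^{2n}$ (see \cite{DR}).
\end{proof}

For instance, every boundary connected sum of copies of $S^4\times D^{N-4}$ is diffeomorphic to a strictly $\Phi$--convex domain of $\RR^N$.

\subsection{Convex boundaries}\hfill

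The boundary of a manifold with a torsion free $G_2$--structure inherits a closed $SL(3,\CC)$--structure. S.~Donaldson calls it \emph{strictly mean-convex} if the differential of the imaginary part of its complex volume form is a positive $(2,2)$--form, and singles out mean-convexity in his study of the boundary value problem for $G_2$--structures \cite{Do}. By \cite[Proposition 1]{Do}, the value of this differential on a complex $2$--plane is a positive multiple of the trace of the second fundamental form on that plane. So his strict condition says precisely that the boundary is strictly $\Phi$--convex.

By a \emph{convex filling} of a closed connected manifold $\Sigma$ of dimension $N-1$ we mean a compact strictly $\Phi$--convex domain with holonomy $G$ whose boundary is diffeomorphic to $\Sigma$.

\begin{corollary}\hfill
\begin{enumerate}
\item A closed connected $6$--manifold $\Sigma$ with fundamental group $\pi$ has a convex filling if and only if it has a spin structure for which the classifying map $\Sigma\to B\pi$ represents zero in $\Omega^{\Spin}_6(B\pi)$.
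\item Every closed simply connected spin $6$--manifold is the strictly mean-convex boundary of a compact manifold with holonomy $G_2$.
\item Every closed $2$--connected $7$--manifold, and in particular every exotic $7$--sphere, has a convex filling with holonomy $\Spin(7)$.
\end{enumerate}
\end{corollary}

\begin{proof}
A convex filling is a spin $4$--handlebody. Conversely, let $V$ be a connected spin $4$--handlebody. Add an open collar, immerse the result in the Bryant--Salamon manifold as in the proof of Theorem \ref{thm:intrinsic}, and apply Theorem \ref{thm:compact} to the induced structure. This makes $V$ a convex filling.

Turning the handles upside down, we see that the pair $(V,\partial V)$ is $(N-5)$--connected when $V$ is a $4$--handlebody. The converse also holds. Indeed, by a theorem of Wall \cite{Wa}, if $(V,\partial V)$ is $l$--connected with $l\le N-4$, then $V$ is built on its boundary with handles of index greater than $l$.

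(1) If $V$ is a convex filling, then $\pi_1(\Sigma)\to\pi_1(V)$ is an isomorphism, so the classifying map extends over $V$. Conversely, let $V$ be a spin null bordism over $B\pi$. Interior surgeries on points and circles make $V$ connected with fundamental group $\pi$. Then $\pi_2(V,\Sigma)$ is a quotient of $\pi_2(V)$. It is finitely generated over $\ZZ\pi$, since it is the second homology group of the universal cover of a $1$--connected finite pair. We kill it by surgeries on $2$--spheres, whose normal bundles are trivial because $V$ is spin.

(2) This follows from (1), since $\Omega_6^{\Spin}=0$.

(3) Such a manifold is spin, and $\Omega_7^{\Spin}=0$. Surgery below the middle dimension makes a spin null bordism $V$ three--connected, and then so is the pair $(V,\Sigma)$.
\end{proof}

\end{document}
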